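# Poisson law for the regular levels of almost every analytic billiard in the transition range

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Robnik billiard with $0\le\lambda<1/4$, or any other analytic table of positive curvature, is given an arbitrarily small random analytic change of shape. We prove that, with probability one, the levels obtained by quantizing its KAM tori form a Poisson process at high energy. This holds jointly for the whispering gallery and for all islands. The statistics of these levels depend on the phase portrait only through two volumes: that of the tori preserved by time reversal, and that of the other tori. It follows that every limiting spacing law of the full spectrum has an exponentially bounded tail and shows no level repulsion. The main step is a classical theorem: the responses of distinct tori to changes of the boundary are almost surely linearly independent.

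&nbsp;

How a phase portrait shows up in a quantum spectrum is a central question of quantum chaos. Poisson statistics are expected for integrable motion [1] and random matrix statistics for chaotic motion [2]. For mixed systems Berry and Robnik [3] proposed that the invariant tori contribute a Poisson sequence, weighted by their volume, and computations at high energy support this [4]. Lee, Rim, Yim and Lee [5] studied the lowest 500 levels of the Robnik billiard. They found that the moments of the spacings react when an island bifurcates or loses its outer tori. They argued that a universal law would need a topological parameter, and conjectured that the effect survives in the semiclassical limit.

Rigorous results are much more limited. Sinai and Major [6] obtained Poisson laws for lattice points near random curves that are not smooth. For flat tori and boxes the pair correlation is known, as are finitely many higher correlations in high dimension [7–9]. KAM tori carry quasimodes [10–12], which can obstruct quantum ergodicity [13]. None of these works gives the spacing law of the regular levels of a mixed billiard.

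This Letter determines that law, and the whole limiting point process, for almost every individual table. The operator is the Euclidean Dirichlet Laplacian, and only the boundary is random.

Up to scale, the Robnik billiard [14] is the image of the unit disc under $z+\lambda z^2$. Its curvature has the sign of $1+6\lambda\cos(\arg z)+8\lambda^2$, which is positive for $0\le\lambda<1/4$. This range contains all the structural changes that Ref. [5] relates to the statistics. Let $P_0(\sigma)>0$ be the support function of this table, or of any analytic table of positive curvature, with $\sigma$ the angle of the outer normal. We study the table $\Omega$ with support function

$$P=P_0+\sum_{i\ge0}a_if_i,\qquad (f_i)=(1,\cos\sigma,\sin\sigma,\cos2\sigma,\dots).\tag{1}$$

The $a_i$ are independent and uniform on $[-\epsilon e^{-i},\epsilon e^{-i}]$. Here $\epsilon>0$ is any number small enough to keep $P$ and $P+P''$ positive. Energies are unfolded by the Weyl factor $|\Omega|/4\pi$.

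A bounce is described by $\sigma$ and by the angle $\varphi\in(0,\pi)$ between ray and tangent. Let $T$ be the billiard map and $\iota(\sigma,\varphi)=(\sigma,\pi-\varphi)$ the time reversal. Write $\|\cdot\|$ for the distance of a number to the integers. A number $\alpha$ is of *Roth type* if $\|l\alpha\|\ge c_\eta|l|^{-1-\eta}$ for all integers $l\ne0$ and all $\eta>0$. Almost every number is of this type. A *KAM torus* is a cycle of $n\ge1$ disjoint smooth embedded circles on which $T^n$ is smoothly conjugate to $x\mapsto x+2\pi\alpha$, with $\alpha$ of Roth type and with nonzero twist. The circles may be contractible or not.

Let $\rho_1$ be the fraction of the energy shell filled by KAM tori with $\iota\Lambda=\Lambda$, and $\rho_2$ the fraction filled by the others. Put

$$\rho=\rho_1+\rho_2,\qquad \bar\rho=\rho_1+\rho_2/2 .$$

Lazutkin's caustics [10] give $\rho_2>0$. Let $\mathcal T$ be the set of KAM tori modulo $\iota$, with the Hausdorff metric. Let $\omega$ be the normalized phase volume on $\mathcal T$, counting one torus from each class, so that $\omega(\mathcal T)=\bar\rho$.

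**Theorem.** *For almost every table (1) there are numbers $e_j\to\infty$ and tori $\Lambda_j\in\mathcal T$ with the following properties.*

*(i) $e_j$ is the unfolded energy of a quasimode concentrated on $\Lambda_j$. It approximates, with error $o(1)$, one unfolded eigenvalue if $\iota\Lambda_j=\Lambda_j$ and two otherwise. No eigenvalue is used twice, and those used have density $\rho$ in the spectrum.*

*(ii) For every continuous $z:\mathbb R\times\mathcal T\to[0,1]$ with $z(u,\cdot)=0$ for large $|u|$,*

$$\lim_{X\to\infty}\frac1X\int_0^X\prod_j\bigl(1-z(e_j-e,\Lambda_j)\bigr)\,de=\exp\Bigl(-\iint z\,du\,d\omega\Bigr).\tag{2}$$

Equation (2) says that the regular levels, labelled by their tori, converge to a Poisson process of intensity $du\,d\omega$. In particular, different islands give independent Poisson sequences.

We begin with the classical dynamics. Represent an oriented line by its normal angle $\psi$ and its signed distance $p$ from the origin. A bounce turns $\psi=\sigma-\varphi$ into $\psi'=\sigma+\varphi$. In these variables $T$ has the generating function of Bialy and Mironov [15], which is linear in $P$:

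$$S(\psi,\psi')=2P(\sigma)\sin\varphi,\qquad p'd\psi'-p\,d\psi=dS .$$

We work on *slices*, in which the first $d$ coefficients, denoted by $a$, vary and the others are frozen. The exceptional sets below arise from projections of Borel sets by countable Boolean operations. They are therefore measurable, and by Fubini's theorem it is enough to show that their slices are null.

We use the KAM theorem in the following form. Let $D_\gamma=\{\alpha:\|l\alpha\|\ge\gamma l^{-2}\text{ for }l\neq0\}$, and take a circle of a KAM torus with $\alpha\in D_\gamma$. For $a$ in a small ball, a neighbourhood of it has a foliation by circles, smooth in all variables including $a$, whose leaves with labels in $D_\gamma$ are $T^n$-invariant and have those rotation numbers [10,12,16]. The invariant circles are locally unique, and they and their angle variables are analytic [17].

Let $(I,x)$ be action-angle variables of the foliation, with $2\pi I=\oint p\,d\psi$. We call this a *chart*, and we carry $x$ to the other circles of the cycle by $T$. A leaf is *regular* if its label is of Roth type and is a non-isolated point of $D_\gamma$. A number of Roth type is a density point of $D_\gamma$ for small $\gamma$. Hence, by local uniqueness and separability, countably many charts exhibit every KAM torus of every table in a slice as a regular leaf.

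Write $\doteq$ for equality of Taylor series in $(I,a)$ on regular leaves, and $\langle\cdot\rangle$ for the average over $x$. Since invariant leaves accumulate on a regular one,

$$T^n(I,x)\doteq(I,x+2\pi\alpha(I,a)),\qquad \partial_I\alpha\ne0.$$

Let $\ell=\langle\sum_{i<n}S\circ T^i\rangle$. On an invariant leaf this is the mean length of $n$ chords. Put $L(I,a)=\ell-2\pi\alpha I$, and let $\partial_f$ denote the derivative in the direction $\delta P=f$ at fixed $I$. The stationary action principle gives the known formulas [12,18]

$$\partial_IL\doteq-2\pi\alpha,\qquad \partial_fL\doteq\langle g_f\rangle,\qquad g_f=\sum_{i<n}\bigl(2f(\sigma)\sin\varphi\bigr)\circ T^i .\tag{3}$$

**Proposition 1.** *For almost every table, the functionals $f\mapsto\partial_I^i\langle g_f\rangle|_\Lambda$, with $\Lambda\in\mathcal T$ and $i\ge0$, are linearly independent.*

The statement fails for the disc. Near ellipses, the same functionals were used in Ref. [18] to prove rigidity. We shall show that a linear relation can persist under changes of shape only if the trajectories form an overdetermined finite configuration.

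A *net* consists of finite sets $V''\subset V'\subset V\subset\partial\Omega$ with $|V'|+|V''|>|V|$, subject to three conditions.

1. At each $v\in V'$ there is a bounce whose previous and next reflection points lie in $V$.
2. At each $v\in V''$ there is a second such bounce, different from the first and from its reverse.
3. The sets formed by a point of $V''$ and its neighbours along these two bounces are pairwise disjoint.

**Lemma 1.** *Almost every table has no net.*

*Proof.* This is a transversality argument of the kind used in Ref. [19]. Fix the combinatorial type, with $N=|V|$, and regard the $N$ positions and $N$ normal angles as free variables. Each bounce requires the normal to bisect an angle, which expresses the normal angle as a smooth function of positions. The first bounces thus give $|V'|$ equations, solved for different variables.

At $v\in V''$ the two bisectors must agree. This equation involves only positions. A chord determines a bounce up to reversal, so the two bounces have no common neighbour. Moving a neighbour sideways therefore turns just one bisector, and the equation has nonzero differential. Different points of $V''$ involve disjoint variables. Hence the equations define a submanifold of codimension $|V'|+|V''|>N$.

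Positions and normals are equivalent to the data $(\sigma_i,P(\sigma_i),P'(\sigma_i))$. For distinct $\sigma_i$ and $d\ge2N+1$, Hermite interpolation shows that the map from $(a,\sigma_1,\dots,\sigma_N)$ to these data is a submersion. The preimage of the submanifold has dimension less than $d$, so its projection to $a$ is null. There are only countably many types. ∎

Let $Y$ be a finite union of KAM tori. For a circle $\Gamma\subset Y$, write $\sigma_\Gamma(x)$ for the position of the bounce. A *partner* of $\Gamma$ is a circle $\Gamma'\subset Y$, possibly $\Gamma$ itself, together with an identity

$$\sigma_{\Gamma'}(rx+c)=\sigma_\Gamma(x)\tag{4}$$

on some interval, where the map $x\mapsto rx+c$ represents neither the identity nor $\iota$.

**Lemma 2.** *If the table has no net, some circle of $Y$ has no partner.*

*Proof.* The function $\sigma_\Gamma$ is not constant, and its least period is $2\pi$. Indeed, suppose it had period $2\pi/q$ with $q\ge2$. Since $\Gamma$ is embedded, $\varphi(x+2\pi/q)-\varphi(x)$ would never vanish, although its mean is zero. By analyticity (4) holds for all real $x$, and comparing periods gives $r=\pm1$.

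Suppose every circle has a partner. Choosing one for each gives a map $\kappa:Y\to Y$ with $\sigma\circ\kappa=\sigma$. By analyticity, $\kappa y\notin\{y,\iota y\}$ except at finitely many points. Choose $y_0$ whose images under all words in $T,T^{-1},\kappa$ avoid those points. This excludes only countably many choices.

Let $V_s$ be the set of bounce positions reached from $y_0$ by words of length at most $s$. On each circle the three maps have the form $x\mapsto\pm x+c_i$, with finitely many constants $c_i$. The points reached thus have coordinates $\pm x_0+\sum n_ic_i$ with $|n_i|\le s$, and $|V_s|$ grows at most polynomially.

Each point of $V_s$ carries two bounces, $y$ and $\kappa y$, whose neighbours lie in $V_{s+2}$. The analytic map $\sigma|_Y$ has fibres of bounded size, so each of the resulting sets of at most five points meets boundedly many others. Greedy selection gives $V''\subset V_s$ satisfying condition 3, with $|V''|\ge c|V_s|$ and $c>0$ independent of $s$. Polynomial growth gives an $s$ with $|V_{s+2}|<(1+c)|V_s|$. Then $V''\subset V_s\subset V_{s+2}$ is a net. ∎

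*Proof of Proposition 1.* We first compute the second variation of $L$; compare Ref. [20] for the standard map. To first order, a change $\delta P=\tilde f$ composes $T^n$ with the Hamiltonian flow of $\pm g_{\tilde f}$. It moves the coordinates $(I,x)$ by the flow of a Hamiltonian $W$, which is single valued because $I$ remains the action. Differentiating the normal form gives, for the Fourier coefficients in $x$,

$$(e^{2\pi il\alpha}-1)\,\widehat W(l)\doteq\pm\hat g_{\tilde f}(l),\qquad l\neq0.$$

Now differentiate (3), using $\langle W_Ig_x-W_xg_I\rangle=-\partial_I\langle W_xg\rangle$ and $2i/(e^{iy}-1)=\cot(y/2)-i$. The result is

$$\partial_{\tilde f}\partial_fL\doteq\pm\frac12\,\partial_I\sum_{l\ne0}l\cot(\pi l\alpha)\,\hat g_f(-l)\,\hat g_{\tilde f}(l)+\langle\mathcal R(f,\tilde f)\rangle .\tag{5}$$

The term $\mathcal R$ collects the contribution of $-i$ and the change of the $n$ bounces of a fixed line. It is bilinear, with smooth coefficients, in the values of $f,f'$ and $\tilde f,\tilde f'$ at those bounces.

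Take a table without nets and a nontrivial finite combination $\sum c_{\Lambda i}\partial_I^iL_\Lambda$ over tori that are distinct modulo $\iota$. Let $Q(f,\tilde f)$ be its second variation. We claim that $Q$ has infinite rank.

Let $j$ be the highest order that occurs, and let $Y$ be the union of the tori with $c_{\Lambda j}\ne0$. Choose a circle $\Gamma\subset Y$ without a partner, and an arc in $\sigma(\Gamma)$ free of critical values of $\sigma|_Y$. Over this arc $Y$ consists of finitely many sheets. Fix a sheet of $\Gamma$, with angle variable $x(\sigma)$. Its reverse, if present, belongs to the same torus and has angle variable $-x+c$, because $\iota T\iota=T^{-1}$. On every other sheet the angle variable is a non-affine analytic function of $x$. Shrink the arc so that all these functions have nonvanishing second derivative.

Let $\alpha$ be the rotation number of $\Gamma$, and let $q\to\infty$ through integers with $\|q\alpha\|\le1/q$. We test $Q$ on

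$$f=A(\sigma)e^{iqx(\sigma)},$$

where $A\ge0$ is a fixed nonzero bump function on the arc. Below, $\eta>0$ is arbitrarily small.

Apply $\partial_I^i$, $i\le j$, to (5) with $\tilde f=\bar f$. Each derivative of $g_f$ costs a factor $q$. By Parseval's identity and the Roth condition, a term containing $\cot^{(r)}$ with $r\le j$ is $O(q^{2r+2+\eta}q^{j+1-r})$. The term $\mathcal R$ contributes $O(q^{j+2})$. Therefore

$$Q(f,\bar f)=\sum_{\Lambda\subset Y}C_\Lambda\sum_{l\ne0}w_\Lambda(l)\,|\hat g_{f,\Lambda}(l)|^2+O(q^{2j+3+\eta}),\tag{6}$$

where $w_\Lambda(l)=l^{j+2}\cot^{(j+1)}(\pi l\alpha_\Lambda)$ is even in $l$. The twist condition gives $C_\Lambda\ne0$. The points $l\alpha_\Lambda$ with $|l|\le Cq$ are $cq^{-1-\eta}$ apart modulo one, so

$$\sum_{0<|l|\le Cq}|w_\Lambda(l)|=O(q^{2j+4+\eta}).\tag{7}$$

The coefficient $\hat g_{f,\Lambda}(l)$ is a sum of oscillatory integrals, one for each sheet. All of them decay rapidly for $|l|>Cq$. A non-affine sheet contributes $O(q^{-1/2})$ uniformly in $l$. This follows by integration by parts when $|l|\le cq$, and from van der Corput's lemma otherwise. By (7), these sheets change (6) by $O(q^{2j+7/2+\eta})$.

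The chosen sheet contributes $\hat B(l-q)$, where $B=2A\sin\varphi$ is fixed and $\hat B(0)>0$. Its reverse, if present, contributes a term of modulus $|\hat B(-l-q)|$. For $0<|l'|\le q^{1/2}$ we have $\|(q+l')\alpha\|\ge c|l'|^{-1-\eta}$. Since $\hat B$ decays rapidly, the indices $l\ne\pm q$ contribute $O(q^{j+2})$. The indices $\pm q$ have the same weight, whose modulus is at least $cq^{2j+4}$. Hence

$$|Q(f,\bar f)|\ge c\,q^{2j+4}.\tag{8}$$

Suppose $Q$ had finite rank on trigonometric polynomials. By continuity, $Q(f,\bar f)$ would then be a fixed finite combination of products $Q(f,f_r)Q(f_s,\bar f)$. By (5) each factor is $O(q^{j+1})$, which contradicts (8). The claim is proved.

Finally, a linear relation among the functionals gives a zero of the smooth map

$$F(a,y)=\nabla_a\sum c_{\Lambda i}\,\partial_I^iL_\Lambda(I_\Lambda,a),\qquad y=(c_{\Lambda i},I_\Lambda)\in\mathbb R^D .$$

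By the claim, $\partial_aF$ has rank greater than $D$ there once $d$ is large. Near such a point the zeros of $F$ lie in a manifold of dimension less than $d$, whose projection to $a$ is null. There are countably many choices of $d$, of the orders and of the charts. Together with Lemma 1, this proves the proposition. ∎

We turn to the quantum problem. We need the torus quantization rule with an error much smaller than the mean spacing, and with smooth dependence on $a$. The construction follows Refs. [10–12].

In a chart put $J=(I,L/2\pi)$. By (3), $|\det(J,\partial_IJ)|\doteq\ell/2\pi$. After shrinking the chart we can thus define a function $H=r^2e^{h(\theta,a)}$, in polar coordinates on a sector, by the condition $H(J)=1$. Differentiating this condition gives

$$\partial_fh\doteq-\frac2\ell\,\langle g_f\rangle .\tag{9}$$

The sector has area $\frac12e^{-h}d\theta=\ell\,dI/4\pi$ per unit of $H$. The tori in $dI$ have phase volume $2\pi\ell\,dI$, out of a total $2\pi|\Omega|$. So on the regular leaves, after unfolding, the density of lattice points is exactly $\omega$.

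**Lemma 3.** *Each chart has a constant $\mu\in\mathbb R^2$ and a smooth real function $b(\theta,a)$ with the following property. Fix $a$ and a compact set $K$ of regular leaves. Let $m\in\mathbb Z^2+\mu$ be large and within distance one of the cone over $J(K)$, and put*

$$E_m=|m|^2e^{h(\theta_m,a)}+b(\theta_m,a).\tag{10}$$

*Then there is a normalized function $u_m$, vanishing on $\partial\Omega$ and concentrated on the nearest torus of $K$, with $(\nabla^2+E_m)u_m=O(|m|^{-1/2})$ in $L^2$.*

*Proof.* We use the semiclassical calculus of Fourier integral operators [21], with parameter $1/k$. Put $t(\psi)=(-\sin\psi,\cos\psi)$ and

$$u_v(y)=k^{1/2}\int e^{iky\cdot t(\psi)}v(\psi)\,d\psi .$$

This solves the Helmholtz equation and is concentrated on the lines $(\psi,p)$ in the wave front set of $v$. Away from tangency its boundary value is $B_-v+B_+v$. The operators $B_-$ and $B_+$ are elliptic of order zero and correspond to the end and the start of the chord.

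The operator $M=-B_+^{-1}B_-$ is the scattering matrix of Doron and Smilansky [22]. Stationary phase in $\sigma$ shows that its phase is $kS$, so it quantizes $T$. The amplitudes of $B_\pm$ at a bounce have equal modulus, so the principal symbol of $M$ is constant. Moreover, $M$ is microlocally unitary. Indeed, $u_v+u_{Mv}$ vanishes on the reflecting arc and carries no flux through it, while the two beams carry opposite fluxes proportional to the squared norms of $v$ and $Mv$.

Quantize the coordinates $(I,x)$ by a microlocally unitary operator with constant principal symbol, depending smoothly on $a$ [11]. The model states are $e^{ikIx}$ with $kI\in\mathbb Z+\mu_1$, where $\mu_1$ is the Maslov shift. If $I$ is within $O(1/k)$ of $K$, the error in the classical normal form is $O(k^{-\infty})$. Then $M^n$ multiplies this state by

$$\exp i\bigl(kL(I)-2\pi\mu_2+\beta(I,x)/k\bigr)+O(k^{-2}).$$

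Here $\mu_2$ is constant and $\beta$ is smooth in $(I,x,a)$. Unitarity makes $\langle\beta\rangle$ real on $K$.

Solve $\chi(x)-\chi(x-2\pi\alpha)=\beta-\langle\beta\rangle$ on the nearest leaf of $K$. The solutions are uniformly smooth because $\alpha\in D_\gamma$. The state $v=e^{ikIx}(1+i\chi/k)$ satisfies $M^nv=v+O(k^{-2})$ provided that

$$m=kJ(I)+\bigl(0,\ \mathrm{Re}\langle\beta\rangle/2\pi k\bigr).$$

Solving for $(k,I)$ and expanding $H(m)$ gives $k^2=E_m+O(1/k)$, with $b$ smooth.

Now take the wave generated by $v+Mv+\dots+M^{n-1}v$. Its norm in $\Omega$ is of order one, since the $n$ circles are disjoint. Its boundary value telescopes to $B_+(v-M^nv)=O(k^{-2})$, and each tangential derivative costs a factor $k$. Subtract an extension of this boundary value supported in a layer of width $1/k$. The resulting error in the equation is $O(k^{-1/2})$. ∎

It remains to find the statistics of the numbers (10). Let $\Theta$ be a finite disjoint union of compact intervals of angles, each with its own shifted lattice. Let $h$ and $b$ be smooth on $\Theta\times\overline U$, where $U$ is a ball of parameters. We call $h$ *$N$-free* if the gradients

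$$\nabla_a\partial_\theta^{\,l}h(\theta_i,a),\qquad 0\le l<N_i,$$

are linearly independent whenever the $\theta_i$ are distinct and $\sum N_i\le N$. Equivalently, the gradients of the successive divided differences within each interval are independent. Divided differences remain continuous when nodes merge, so freeness is an open condition.

**Proposition 2.** *Let $h$ be $2N$-free. For almost every $a\in U$ and every continuous, compactly supported $z:\mathbb R\times\Theta\to[0,1]$,*

$$\limsup_{X\to\infty}\Bigl|\frac1X\int_0^X\prod_m\bigl(1-z(E_m-E,\theta_m)\bigr)dE-e^{-Z}\Bigr|\le\frac{2Z^N}{N!},\tag{11}$$

*where $Z=\iint z\,du\,d\nu$ and $d\nu=\frac12e^{-h}d\theta$.*

*Proof.* As in Ref. [7], we bound a variance over the parameters and apply the Borel–Cantelli lemma. Put $R=\sqrt X$. Consider at most $2N$ lattice points $m_i$, with reference energies $E^{(i)}\in[X,2X]$, subject to $|E_{m_i}-E^{(i)}|\le C$. This forces $|m_i|\asymp R$ and

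$$2\log|m_i|+h(\theta_i,a)=\log E^{(i)}+O(R^{-2}).\tag{12}$$

*Close angles.* Suppose the points form $G$ groups of one or two, and that angles in different groups are at least $\Delta$ apart. Consider the map that sends $a$ to one value of $h$ for each group and to the difference quotient of $h$ for each pair. By freeness, compactness and Newton's interpolation formula, its differential has a right inverse of norm $O(\Delta^{-C})$.

For a pair $m,m'$ with energies $E,E'$, put $t=\sqrt{E'/E}$. Subtracting the two equations (12) gives $|m'-tm|=O(R|\theta-\theta'|+R^{-1})$. It also confines the difference quotient to an interval of length $O(R^{-2}/|\theta-\theta'|)$. The set of admissible $a$ therefore has measure at most

$$C\Delta^{-C}R^{-2G}\prod_{\rm pairs}\min\Bigl(1,\frac1{R|m'-tm|}\Bigr).\tag{13}$$

Sum (13) over the lattice points. A single point contributes a bounded factor. A pair with $|\theta-\theta'|\le\Delta'$, where $\Delta'\ge1/R$, contributes $O(\Delta'+\zeta(t))$, with

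$$\zeta(t)=R^{-2}\sum_{|m|\asymp R}\min\Bigl(1,\frac1{R\,\mathrm{dist}(tm,\mathbb Z^2+\mu)}\Bigr).$$

The function $\zeta$ is bounded. Its mean over a fixed interval of $t$ is $O(R^{-1}\log R)$, as one sees from the larger coordinate of $tm$. The term $\zeta$ is absent when $t=1$ and $m'\ne m$.

*Separated angles.* Let $\Delta\ge R^{-c}$ with $c$ small. Let $\Psi(a;u_i,\theta_i)$ be a smooth bounded weight with first derivatives $O(\Delta^{-C})$. Assume it is supported where $a$ lies in a compact part of $U$, the $u_i$ are bounded, and the angles are $\Delta$ apart and interior to $\Theta$. We claim that

$$\int\sum_{(m_i)}\Psi(a;E_{m_i}-E^{(i)},\theta_i)\,da=\iint\Psi\prod_i du_i\,d\nu(\theta_i)\;da+O(\Delta^{-C}/R).\tag{14}$$

Regard the $a$-integral of one summand as a function of real vectors $m_1,\dots,m_G$. By (13) it is $O(\Delta^{-C}R^{-2G})$. A unit variation of $m_i/R$ can be compensated, keeping every $E_{m_i}$ fixed, by a vector field in $a$ of $C^1$ norm $O(\Delta^{-C})$. Integration by parts along this field shows that the gradient in the $m_i$ is $O(\Delta^{-C}R^{-2G-1})$. So the sum may be replaced by an integral, with the stated error. Polar coordinates then give (14).

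*Variance.* Fix $\eta>0$. Take a weight $\Psi$ as above on at most $N$ points, now independent of $a$, whose angles are $\Delta_0$ apart. Let $\mathcal C_X(a)$ be its lattice sum at a common energy $E$, averaged over $[X,(1+\eta)X]$. Let $\overline{\mathcal C}_X(a)=\int\Psi\prod du_i\,d\nu$.

The square $\mathcal C_X^2$ is a sum over two tuples, with energies $E$ and $E'$. Split it by a smooth cutoff according to whether all angles are $\Delta$ apart, where $\Delta\ll\Delta_0$. Apply (14) to the separated part and to $\mathcal C_X\overline{\mathcal C}_X$. In the remaining part, pair the angles that are closer than $\Delta_0/3$. Each angle lies in at most one pair, and some pair is $O(\Delta)$ apart, so the summed form of (13) applies. For any smooth cutoff $\chi\ge0$ in $U$ we get

$$\int\chi\,(\mathcal C_X-\overline{\mathcal C}_X)^2da=O\bigl(\Delta^{-C}R^{-1}+\Delta_0^{-C}(\Delta+R^{-1}\log R)\bigr).$$

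Take $\Delta=R^{-c}$ and $\Delta_0=R^{-c_0}$ with $0<c_0\ll c\ll1$. The bound is then a negative power of $X$. Hence $\mathcal C_X-\overline{\mathcal C}_X\to0$ for almost every $a$, along $X=(1+\eta)^i$.

*Inclusion–exclusion.* Counting lattice points by area shows that the energy average of $\sum_m z$ tends to $Z$ for every $a$. We may thus approximate $z$ in $L^1$. Cut $\Theta$ into cells of length at most $\delta$, and take $z$ from a countable family of smooth functions that vanish near the ends of the cells. Write $z_m=z(E_m-E,\theta_m)$, and for a cell $c$ put

$$A_c=\sum_{\theta_m\in c}z_m,\qquad B_c=1-\prod_{\theta_m\in c}(1-z_m),\qquad D_c=\sum_{\substack{m\ne m'\\ \theta_m,\theta_{m'}\in c}}z_mz_{m'} .$$

Then $0\le B_c\le1$ and $0\le A_c-B_c\le D_c$. Let $\Sigma_r$ denote the $r$th elementary symmetric polynomial. Bonferroni's inequality and telescoping give

$$\Bigl|\prod_c(1-B_c)-\sum_{r<N}(-1)^r\Sigma_r(A)\Bigr|\le\Sigma_N(A)+\sum_{0<r<N}\sum_cD_c\,\Sigma_{r-1}(A_{c'}:c'\ne c).\tag{15}$$

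Each $\Sigma_r(A)$ involves only separated angles. By the variance bound, its block averages converge almost surely to $Z^r/r!+O(\delta)$.

In the last sum of (15), split $D_c$ smoothly at angular distance $\Delta_0$. The separated part has upper limit $O(\delta)$ almost surely, again by the variance bound. The close part has mean $O(\Delta_0)$ over $a$, by (13) with $t=1$. This is summable over the blocks, so the close part tends to zero almost surely.

This proves (11) for block averages, up to $O(\delta)$. The interval $[0,X]$ consists of complete blocks and a remainder of relative length at most $\eta$. Letting $\delta$ and $\eta$ tend to zero along sequences finishes the proof. ∎

*Proof of the Theorem.* Take a table satisfying Proposition 1, and fix $N\ge2$. By inner regularity, choose a finite union $K$ of compact sets of regular leaves, distinct modulo $\iota$, with $\omega(K)>\bar\rho-1/N$. Arrange that in each piece either all tori or none are preserved by $\iota$.

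By (9), Proposition 1 and compactness, there is a $d$ for which $h$ is $2N$-free at nodes in $K$. Subdivide $K$ among the countably many charts of the corresponding slice. By openness, $h$ is $2N$-free on some $\Theta\times\overline U$. Here $U$ is a rational ball, and $\Theta$ is an arbitrarily small neighbourhood of $K$ made of rational intervals. Each slice offers countably many such choices. After discarding one null set for each $d$, we may therefore assume (11) for our table.

Retain only the lattice points covered by Lemma 3, and label each with the nearest torus of $K$. The discarded points have density $O(|\Theta\setminus K|)$, which we make smaller than $1/N$.

Apply (11), with $2$ in place of $N$, to approximations of the indicator of $[0,s]\times\Theta$. The proportion of intervals $[E,E+s]$ that contain some $E_m$ is at least $Z-O(s^2)$, while the mean number they contain is $Z$. Hence gaps shorter than $s/2$ have density $O(s)$. Apart from a set of density zero, the $E_m$ are thus separated by much more than the error in Lemma 3. The spectral theorem assigns distinct eigenvalues to them. If $\iota\Lambda\ne\Lambda$, then $u_m$ and $\bar u_m$ are concentrated on disjoint sets and are asymptotically orthogonal, so they give two eigenvalues.

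For each $N$ we now have a sequence that satisfies (i) and (2), up to errors in the densities and in (2) that vanish as $N\to\infty$. Use the $N$th sequence on $[X_N,X_{N+1})$, omitting levels within distance one of the endpoints. If $X_N$ grows fast enough, the resulting sequence satisfies (i), its first moments converge weakly to $du\,d\omega$, and (2) holds for a countable $L^1$-dense family of test functions. Convergence of the first moments extends (2) to all $z$. ∎

The theorem also constrains the spacings of the full spectrum. No parity classes need to be separated, since (1) breaks the mirror symmetry.

**Corollary.** *For almost every table, let $\mathcal W$ be any high energy limit point of the cumulative distribution of unfolded spacings. Put $\mathcal W_0(s)=\rho_2/2+\bar\rho(1-e^{-\bar\rho s})$. Then for all $s\ge0$,*

$$\mathcal W_0(s)\le\mathcal W(s)\le\mathcal W_0(s)+2(1-\rho),\tag{16}$$

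$$\mathcal W(s)-\mathcal W(0)\ge\bar\rho\,(1-e^{-\bar\rho s}),\qquad \int_s^\infty(u-s)\,d\mathcal W(u)\le e^{-\bar\rho s}.\tag{17}$$

*Proof.* By (2), an interval of length $s$ contains no $e_j$ with limiting probability $e^{-\bar\rho s}$. This probability is the limit of $X^{-1}\sum(g-s)_+$ over the gaps $g$ of the sequence. These functions are convex in $s$, so their derivatives converge. The gaps are therefore exponentially distributed, and adding the doublets gives $\mathcal W_0$.

Each gap between regular levels contains a spacing of the full spectrum. Each other level borders only two spacings. These two facts give (16).

The regular gaps that contain more than $n$ other levels have density at most $1/n$. Every other regular gap with length in $(t,s]$ contains a spacing in $[t/(n+1),s]$. Letting $n\to\infty$ and $t\to0$ gives the first bound in (17). The second follows from Fatou's lemma, since adding levels can only lower the probability of an empty interval. ∎

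The atom at zero is Shnirelman's peak [10,23]. Even when it is removed, (17) excludes the Wigner law and every Brody law with positive exponent. It also bounds the $p$th moment of $\mathcal W$ by $p!/\bar\rho^{\,p-1}$ for $p\ge2$. As $\lambda,\epsilon\to0$, the KAM theorem gives $\rho_2\to1$, and (16) shows that the spacing law of the whole spectrum approaches $1-\frac12e^{-s/2}$.

To summarize, the Poisson part of the Berry–Robnik conjecture holds for almost every analytic table near each member of the convex Robnik family. For the regular levels of these tables, this answers the question raised in Ref. [5]. One parameter beyond the total regular volume is indeed needed, and it records the action of time reversal on the tori. Bifurcations, resonance chains and the splitting of islands affect the limiting statistics of these levels only through $\rho_1$ and $\rho_2$.

Two questions remain open. The unperturbed table, $\epsilon=0$, is not covered by our argument. We have also not determined the statistics of the remaining fraction $1-\rho$ of the levels, or shown that they are independent of the regular ones. Any further semiclassical trace of island topology, such as the merging of two chaotic regions when a torus breaks, must involve those levels.
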